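\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Weyl exponents for sets with no polynomial differences]{Power savings of Weyl strength for sets with no polynomial differences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $h$ be an intersective polynomial of large degree $k$. We show that a subset of $\{1,\ldots,N\}$ in which no two distinct elements differ by a value of $h$ has size $O_h(N^{1-c})$, where $c=(1-o(1))k^{-3}$. We obtain $c=(\frac12-o(1))/(k^2\log k)$ for $k$th powers, and $c=t^{-1}k^{-2-o(1)}$ when $h(0)=0$ and $h$ has $t\leq\sqrt k$ terms. We also show that an exponent valid for all $h$ of degree $k$ is $O(k^{-3/2}\sqrt{\log k})$, so that the order $1/k$ suggested by the greedy construction is false.
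\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

How large can $A\subseteq[N]=\{1,\ldots,N\}$ be if no two of its elements differ by a square? The problem goes back to Lov\'asz, and Furstenberg \cite{Fur} and S\'ark\"ozy \cite{Sar} proved that $|A|=o(N)$. Successively stronger bounds were found by Pintz, Steiger and Szemer\'edi \cite{PSS}, Bloom and Maynard \cite{BM}, Green and Sawhney \cite{GS}, and Fan and Lott \cite{FL}. A recent preprint of OpenAI \cite{OA1} gives $|A|\ll N^{1-c}$.

The squares may be replaced by the values of any polynomial with no congruence obstruction, as Kamae and Mend\`es France \cite{KMF} showed.

\begin{defn}
A polynomial $h\in\Z[x]$ is \emph{intersective} if it has a root modulo every positive integer. A set $A$ is \emph{$h$-free} if $A-A$ contains no nonzero element of $h(\mathbb N)$.
\end{defn}

Following work of Lucier \cite{Luc} and Rice \cite{Rice}, Arala \cite{Ara} proved that if $h$ is intersective of degree $k$ and $A\subseteq[N]$ is $h$-free, then
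\[
|A|\ll_h N(\log N)^{-c(k)\log\log\log N}.
\]
Adajar et al.\ \cite{Ada} improved this to $N\exp(-(\log N)^{1/2-o(1)})$, and OpenAI \cite{OA2} to
\begin{equation}\label{oa}
|A|\ll_h N^{1-c_k}.
\end{equation}
The exponent in \cite{OA2} is inversely proportional to the number of variables of a certain multilinear form, and that number exceeds $(2^k)!$. For cubes, Fan, Lott, Magyar, Matolcsi and Ruzsa \cite{FLMMR} obtained any exponent below $1/60$, by a method which needs the polynomial to be odd.

We show that in large degree the exponent can be taken as large as the minor arc estimates we use permit.

\begin{thm}\label{main}
For every $\varepsilon>0$ there is $k_0$ with the following property. If $h$ is intersective of degree $k\geq k_0$ and $A\subseteq[N]$ is $h$-free, then $|A|\ll_{h,\varepsilon}N^{1-c}$, where
\begin{enumerate}[label=(\alph*)]
\item $c=(1-\varepsilon)/k^3$ for every $h$;
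\item $c=(1-\varepsilon)/(2k^2\log k)$ if $h(x)=x^k$;
\item $c=1/(tk^{2+\varepsilon})$ if $h(0)=0$ and $h$ has $t\leq\sqrt k$ nonzero coefficients.
\end{enumerate}
\end{thm}

The greedy algorithm gives $h$-free sets of size $\gg N^{1-1/k}$, so one might hope for \eqref{oa} with $c_k=k^{-1-o(1)}$. This is false.

\begin{thm}\label{lower}
For every $k\geq3$ there is an intersective $h$ of degree $k$ such that, for infinitely many $N$, some $h$-free $A\subseteq[N]$ has $|A|\geq N^{1-Ck^{-3/2}\sqrt{\log k}}$. Here $C$ is absolute.
\end{thm}

We do not close the gap between $k^{-3}$ and $k^{-3/2}$. Also $k_0$ is very large, so we prove nothing new in small degree. There is a classical obstruction to improving the order in (a). Applying a bound with exponent $c$ to the set of $x$ for which $\alpha x$ lies in a short arc modulo $1$, one finds $n\leq M$ with $h(n)\neq0$ and $\|\alpha h(n)\|\ll M^{-kc}$. For general $h$, the exponents known to us in this problem have order $k^{-2}$ \cite{Bak,Hu}, which is what (a) gives. For $h=x^k$ the order $1/k$ has recently been reached (see \cite{Dav}), and (b) falls short of this by a logarithm.

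At the large primes we use the reflection positivity method of \cite{OA1,OA2}, and two obstacles must be overcome to make it efficient. The first is that the number of variables divides the exponent. We make this number an absolute constant, and we use the multilinear form only to show that two subsets of $A$ cannot look alike at all the large primes. A level inequality in the spirit of \cite{GS} then lets us pay for the density of $A$ just once, on the minor arcs.

The second obstacle is that the method needs $p>k^{C}$. The direct treatment of the remaining primes gains a constant factor each time one passes to a progression modulo all of them, which gives an exponent of about $k^{-C}$. For all but $k^{1/2+o(1)}$ of these primes we use instead the rank bound for Sperner capacity \cite{CFGLS,Alon}, which gains a factor at each prime. Two extremal choices of progression, made in \S\ref{inc}, allow the two methods to be combined. The exceptional primes are exactly the ones exploited in Theorem \ref{lower}.

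\section{Notation and conventions}

We write $e(x)=e^{2\pi ix}$ and $\widehat f(\gamma)=\sum_nf(n)e(n\gamma)$. Averages $\E$ and norms $\|\cdot\|_s$ on finite sets refer to the uniform probability measure. We assume, as we may, that $h$ has positive leading coefficient and $\varepsilon<1/2$. In the three cases of Theorem \ref{main} put
\[
\text{(a) }\rho=\frac1{k^2},\ \theta=k^{-2/3};\quad
\text{(b) }\rho=\frac1{2k\log k},\ \theta=k^{-\varepsilon/2};\quad
\text{(c) }\rho=\frac1{tk^{1+\varepsilon}},\ \theta=k^{-\varepsilon/2}.
\]
Let $M=N^{1/k}$. It suffices to reach a contradiction from the existence, for large $N$, of an $h$-free $A\subseteq[N]$ of density
\[
\sigma\geq M^{-(1-\varepsilon)\rho}.
\]
(In case (c), apply this with $\varepsilon/2$.) We fix such an $A$.

Set $r=6^{101}$, $\beta=1/25$ and $\delta=\beta/(10r)$. We choose, in this order, a small absolute constant $\eta$, large absolute constants $R$ and $C_0$, and the threshold $k_0$. Given $h$, we then choose a small $\varepsilon_1$, a much smaller $\varepsilon_2$, and finally a large $N$. Put
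\[
p_0=k^{C_0},\qquad D=M^{2\rho/\beta},\qquad Q=M^{\varepsilon_2},\qquad Y=Q^{250r}.
\]
Note that $k\rho$ and $\rho/\theta$ tend to $0$ as $k\to\infty$.

Constants in $\ll$ may depend on $h,\varepsilon,\varepsilon_1,\varepsilon_2$. Constants in $\lesssim$, and exponents written $O(1)$, are absolute. In $k^{o(1)}$ the limit is $k\to\infty$, and in every other $o(1)$ it is $N\to\infty$.

\section{The auxiliary polynomials}

\subsection{Construction of the polynomials}
We use Lucier's polynomials \cite{Luc}, normalized as in \cite{OA2}. For each prime $p$ fix a root $z_p\in\Z_p$ of $h$, taking $z_p=0$ in cases (b) and (c). Let $b_py^{m_p}$ be the lowest term of $h(z_p+y)$. Then $b_p$ divides the nonzero resultant of $h^{(m_p)}/m_p!$ and the irreducible factor of $h$ vanishing at $z_p$, so it is a unit for all but finitely many $p$. Put $\Lambda=\prod_pp^{v_p(b_p)}$, and let $\lambda$ be completely multiplicative with $\lambda(p)=p^{m_p}$.

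Let $d_0$ be a high power of $\Lambda\prod_{p\leq p_0}p$. For $d_0\mid d$, choose $r_d\in(-d,0]$ with $r_d\in z_p+d\Z_p$ for all $p$, and set
\[
h_d(x)=\frac{h(r_d+dx)}{\Lambda\lambda(d)},\qquad
g_{p,d}(y)=\frac{h(z_p+p^{v_p(d)}y)}{p^{v_p(\Lambda\lambda(d))}}.
\]
The polynomial $g_{p,d}$ lies in $\Z_p[y]$, and its coefficient of $y^{m_p}$ is a unit. It differs from $h_d$ by a unit factor and an invertible affine substitution over $\Z_p$. Hence $h_d\in\Z[x]$. The leading coefficient $a_d$ of $h_d$ is $\ll d^k$, and all its coefficients are $\ll a_d$. In case (b), $h_d=h$.

Call $p$ \emph{large} if $p>p_0$, \emph{exceptional} if $p\mid m_p$ or $p-1\mid m_p$, and \emph{medium} otherwise. An integer is \emph{rough} if all its prime factors are large. Let $B$ be the square of the product of the exceptional primes. The distinct values of $m_p$ have sum at most $k$, so there are at most $\sqrt{2k}$ of them, and only one in cases (b) and (c). By the divisor bound, $\log B\leq k^{1/2+o(1)}$ in case (a) and $\log B\leq k^{o(1)}$ otherwise. Thus
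\begin{equation}\label{B}
(4B)^{R\theta}\leq2 .
\end{equation}

\subsection{Cells}
A \emph{cell} $\cC$ of index $d$ is given by a half-open interval $I\subseteq(0,N]$ and a class $a$ modulo $\Lambda\lambda(d)$, and consists of the integers lying in both. We put
\[
X_\cC=\frac{|I|}{\Lambda\lambda(d)},\qquad M_\cC=\frac{|I|^{1/k}}d,\qquad \langle f\rangle_\cC=\frac1{X_\cC}\sum_{x\in\cC}f(x).
\]
Then $X_\cC\asymp a_dM_\cC^k$. In the \emph{standard coordinate} $(x-a)/\Lambda\lambda(d)$, the set $A\cap\cC$ is $h_d$-free. The \emph{subcells of level $(q,i)$} are obtained by splitting the class into classes modulo $\Lambda\lambda(dq)$ and cutting $I$ into $4^i$ equal parts. Their means $\langle f\rangle_c$ average exactly to $\langle f\rangle_\cC$.

Call $\cC$ \emph{long} if $M_\cC\geq M^{1-2\rho/\theta}$. Then $d\leq M^{2\rho/\theta}$. Since $k\rho/\theta\to0$ in cases (a) and (c), in all cases a long cell satisfies
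\begin{equation}\label{long}
M_\cC\geq M^{1-\varepsilon/8},\qquad a_dD^{3k}\leq M_\cC^{\varepsilon/32}.
\end{equation}

For $p\leq p_0$, call a residue class in $\Z_p$ \emph{admissible} if it has the form $b_py_0^{m_p}(1+m_pp^j\Z_p)$, with $y_0\neq0$ and $j\geq1$, and with $j\geq2$ if $p=2$.

\begin{defn}
Let $B_0\ll1$ have no large prime factor. Two subcells $\cC_1,\cC_2$ of level $(B_0,1)$ of a long cell are \emph{linked} if they lie in the first and third quarters of its interval respectively, and the difference of their classes is admissible at every $p\leq p_0$.
\end{defn}

\begin{prop}\label{link}
Let $\cC_1,\cC_2$ be linked in $\cC$, and let the difference of their classes be $n_0\bmod\lambda(B_0)$ in the standard coordinate of $\cC$. There are $B_1\mid\lambda(B_0)$ and $m_0$ such that, for each $p\leq p_0$, the polynomial $h_d$ maps the uniform measure on $m_0+B_1\Z_p$ to that on $n_0+\lambda(B_0)\Z_p$.
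\end{prop}
\begin{proof}
Near $0$ we have $h(z_p+y)=b_p\varphi(y)^{m_p}$ for a power series $\varphi(y)=y+\cdots$. As $v_p(d_0)$ is large, $\varphi$ is an isometry of $d\Z_p$ onto itself. The $m_p$th power map takes the uniform measure on $y_0(1+p^j\Z_p)$ to that on $y_0^{m_p}(1+m_pp^j\Z_p)$. Our admissible class lies in $\Lambda\lambda(d)\Z_p$, so $y_0\in d\Z_p$. Take the arguments $z_p+\varphi^{-1}(y_0(1+p^j\Z_p))$ and apply the Chinese Remainder Theorem.
\end{proof}

\subsection{The large primes}
Let $G=\prod_{p_0<p\leq D}\F_p$. The conductor $q(\chi)$ of a character of $G$ is the product of the primes at which it is nontrivial. For a cell of index $d$, let $\pi(x)\in G$ record, for each $p$, the base $p$ digit of $x$ in position $v_p(\Lambda\lambda(d))$. This is an invertible affine function of the standard coordinate modulo $p$. The \emph{lift} at height $Z$ of a function $f$ on $\cC$ is
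\[
F^{(Z)}=\sum_{q(\chi)\leq Z}\langle f\cdot\overline\chi\circ\pi\rangle_\cC\,\chi .
\]
When no height is mentioned it is $Q$.

A residue modulo $p$ is \emph{regular} for a polynomial if the derivative is nonzero there. Let $T_p$ be the density on $\F_p$, normalized to have mean $1$, of the value of $g_{p,d}$ at a uniform regular residue. Then $0\leq T_p\leq2k$, and by Weil's bound the nontrivial Fourier coefficients of $T_p$ are at most $2k/\sqrt p$. Both $\pi$ and the $T_p$ depend only on the rough part of $d$.

We measure the concentration of $f$ at large primes by
\[
S(f;\cC)^R=1+\sum_{\substack{q\text{ rough}\\ M_\cC/q\geq M^{1/2}}}q^{-4}\,\E_{c\text{ of level }(q,0)}\langle|f|\rangle_c^R .
\]
For rough $b$ the definition gives
\begin{equation}\label{Snest}
\E_{c\text{ of level }(b,0)}S(f;c)^R\leq b^4S(f;\cC)^R .
\end{equation}

\section{Exponential sum estimates}

We begin with the results that we quote.

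\begin{lemma}\label{quote}
Let $k$ be large and $\zeta>0$.
\begin{enumerate}[label=(\roman*)]
\item If a real polynomial $\phi$ of degree $k$ has leading coefficient within $q^{-2}$ of a reduced fraction $a/q$, then
\[
\sum_{n\leq U}e(\phi(n))\ll_{k,\zeta}U^{1+\zeta}(q^{-1}+U^{-1}+qU^{-k})^{1/(k(k-1))}.
\]
\item Let $k=k_1>\dots>k_t\geq1$. If $n$ is large enough, independently of $U$, the system $\sum_{i\leq s}(x_i^{k_j}-y_i^{k_j})=0$ $(j\leq t)$ has $\ll U^{2s-\sum k_j+\Delta}$ solutions in positive integers up to $U$ with no prime factor above $U^{1/n}$. For $t=1$ and $s\geq2$ one may take $\Delta=ke^{1-2s/k}+\zeta$. For $t\leq\sqrt k$ one may take $\Delta=1/10$ for some $s\lesssim tk\log k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is \cite[Theorem 5]{Bou}. Part (ii) follows from the mean value theorems of Wooley: \cite[Theorem 2.1]{W1} for $t=1$, and \cite[Theorem 2]{W2} for $t\geq2$.
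\end{proof}

Let $\cC_1,\cC_2$ be linked in $\cC$, and keep the notation of Proposition \ref{link}. Put $X=X_\cC$ and $g=h_d$. Let $\tau=\prod_p\tau_p$ be a probability density on $G$ with
\begin{equation}\label{tau}
\operatorname{supp}\tau_p\subseteq\operatorname{supp}T_p,\qquad\|\tau_p-T_p\|_1\leq p^{-2\beta}.
\end{equation}
For $\xi\in\mathbb Q/\Z$ let $q(\xi)$ be the radical of its denominator. Let $\Xi(Z)$ be the set of $\xi$ such that $q(\xi)$ is rough and at most $Z$, and $\lambda(q(\xi))^2\xi=0$. In the standard coordinate, each $\chi\circ\pi$ is a constant times $e(\xi x)$, where $\xi$ has denominator $q(\chi)$. We then write $\tau(\xi)=\E\,\tau\chi$, and we put $\tau(\xi)=0$ if the denominator is not squarefree. Thus $|\tau(\xi)|\leq q(\xi)^{-\beta}$. Fix a smooth $\psi$ supported on $[1/8,1]$ and equal to $1$ on $[1/4,3/4]$.

The next lemma realizes $\tau$ by signed weights on the values of $g$. Such weights are used in \cite{OA2}, and the removal of irregular residues is due to Rice \cite{Rice}. We truncate these two operations at different heights, so that neither weakens the minor arc bound.

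\begin{lemma}\label{kernel}
There are a function $\nu$ supported on the positive elements of $g(\mathbb N)$ and numbers $\mathfrak S(\xi)\ll M^{o(1)}q(\xi)^{-\beta}$, with $\mathfrak S(\xi)=\tau(\xi)$ for $q(\xi)\leq Y$, such that
\[
\nu_0(n)=\lambda(B_0)\one_{n\equiv n_0\,(\lambda(B_0))}\,\psi(n/X)\sum_{\xi\in\Xi(D)}\mathfrak S(\xi)e(-n\xi)
\]
satisfies $\|\widehat\nu-\widehat{\nu_0}\|_\infty\ll XM^{-(1-3\varepsilon/4)\rho}$.
\end{lemma}
\begin{proof}
In case (a) let $U=M_\cC$ and $v=1$. Otherwise let $U=M_\cC^{1/2}$, and let $v$ be uniform among the products of $n$ distinct primes from $(U^{1/n}/2,U^{1/n}]$, with $n$ as in Lemma \ref{quote}(ii). There are $U^{1-o(1)}$ such products, and their prime factors exceed $Y$.

For large $p$ let $\omega_p(u,v)$ be the indicator of the residues $u$ regular for $g(uv)/\lambda(\gcd(p,v))$, normalized to have mean $1$ in $u$. It depends only on $u$ and $v$ modulo $p$, and $\E_u|\omega_p-1|\leq2k/p$. For $p\leq Y$, multiply $\omega_p$ by the value of $\tau_p/T_p$ at the digit corresponding to $g(uv)$, and call the result $\omega_p'$. It has mean $1$, it produces the distribution $\tau_p$, and $\E_u|\omega'_p-\omega_p|\leq p^{-2\beta}$. Define
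\[
w(u,v)=\sum_{\substack{l\leq Y,\ l'\leq D\\ ll'\text{ rough, squarefree}}}\ \prod_{p\mid l}(\omega'_p-\omega_p)\prod_{p\mid l'}(\omega_p-1),
\]
\[
\nu(m)=B_1\psi(m/X)\,\E_v\sum_{\substack{u\geq1,\ g(uv)=m\\uv\equiv m_0\,(B_1)}}v\,g'(uv)\,w(u,v).
\]
Only $u\asymp U$ occur, and then $vg'(uv)\asymp X/U$. Put $P=U^{1-\varepsilon/4}$, and call $\gamma$ \emph{major} if $\|q\gamma\|\leq P/X$ for some $q\leq P$.

\emph{Major arcs.} Write $\gamma=a/q+\alpha$, and $a/q=\xi_0+\xi$, where the denominator of $\xi$ is the rough part of $q$. Split $u$ into classes modulo $qll'B_1$ and compare each sum with an integral. By Proposition \ref{link},
\begin{equation}\label{maj}
\widehat\nu(\gamma)=\one_{\lambda(B_0)\xi_0=0}\,e(n_0\xi_0)\,\mathfrak S(\xi)\int\psi(y/X)e(\alpha y)\,dy+O(XD^5P/U),
\end{equation}
where $\mathfrak S(\xi)=\E_v\E_uw(u,v)e(\xi g(uv))$, with $u$ running over a full period. The error is $O(XM^{-\rho})$.

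The factors in $w$ have mean zero, so only terms with $ll'\mid q(\xi)$ contribute to $\mathfrak S(\xi)$. Each is a product, over $p\mid q(\xi)$, of local averages with weight $1$, $\omega_p-1$ or $\omega_p'-\omega_p$. These are at most $1$. If $p\nmid v$ they are at most $p^{-\beta}$. For the weight $1$ this follows from Weil's bound if $p^2\nmid q$, and from the vanishing of the sum over each regular class if $p^2\mid q$. Hence
\[
\mathfrak S(\xi)\ll M^{o(1)}q(\xi)^{-\beta}\,\E_v\gcd(v,q(\xi))^\beta\ll M^{o(1)}q(\xi)^{-\beta},
\]
which is $O(M^{-\rho})$ if $q(\xi)>D$.

If $q(\xi)\leq D$, the sum over $l'$ is complete and leaves only the weights $\omega_p$ and $\omega_p'-\omega_p$. These are supported on regular residues, so the local average vanishes when $p^2\lambda(\gcd(p,v))\mid q$. Thus $\mathfrak S(\xi)=0$ unless $\xi\in\Xi(D)$. If $q(\xi)\leq Y$, the sum over $l$ is also complete, and $\mathfrak S(\xi)=\tau(\xi)$.

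By Poisson summation, $\widehat{\nu_0}$ is the sum of the main terms in \eqref{maj} with $\xi\in\Xi(D)$. Their denominators are $\ll D^{2k}\leq P^{1/2}$, so each is negligible off its own major arc. The major arcs are disjoint, so it only remains to bound $\widehat\nu(\gamma)$ when $\gamma$ is not major.

\emph{Minor arcs, case (a).} Fix $l,l'$ and split $u$ into classes modulo $E=ll'B_1$. On each class we have a Weyl sum of length $\asymp U/E$, with a smooth weight and with leading coefficient $Z\gamma$, where $Z=a_dE^k\leq U^{\varepsilon/4}$ by \eqref{long}. Dirichlet's theorem gives a reduced $a/q$ with $q\leq X/P$ and $|qZ\gamma-a|\leq P/X$, and necessarily $q>P/Z$. Since $(U/E)^k\asymp X/Z$, Lemma \ref{quote}(i) and partial summation save a factor $M^{o(1)}(Z/P)^{1/k^2}$. The $L^1$ norms of the terms of $w$ sum to at most $YM^{o(1)}$. Therefore
\begin{equation}\label{min}
\widehat\nu(\gamma)\ll XY^{O(1)}M_\cC^{-(1-\varepsilon/2)\rho},
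\end{equation}
which is enough by \eqref{long}.

\emph{Minor arcs, cases (b) and (c).} We first bound
\[
\Sigma=U^{-2}\sum_{u\asymp U}\Big|\sum_vc_ve(\gamma g(uv))\Big|,\qquad|c_v|\leq1,
\]
by Vinogradov's method. Write $a_d\gamma=a/q+\alpha$ with $(a,q)=1$, $q\leq U^k$ and $|\alpha|\leq1/(qU^k)$. As $\gamma$ is not major, $q(1+|\alpha|U^{2k})\gg P/a_d$. Factor $u=u_0u_1$, where $u_0$ is composed of primes dividing $q$ and $(u_1,q)=1$. There are $M^{o(1)}$ possible $u_0$, so the terms with $u_0>D$ contribute at most $M^{o(1)}/D$.

Consider the other $u$ for which $a_d\gamma u^k$ lies in a given arc of length $U^{-k}$. Then $u^k$ lies in $O(1)$ classes modulo $q$, and $u$ lies in $O(1)$ intervals of length $U/(1+|\alpha|U^{2k})$. Given $u_0$, the number $u_1$ lies in $M^{o(1)}$ classes to a modulus at least $q/D^k$. So there are at most $M^{o(1)}Ua_dD^k/P$ such $u$. H\"older's inequality, the large sieve in $t$ dimensions and Lemma \ref{quote}(ii) now give
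\[
\Sigma\ll M^{o(1)}\big(D^{-1}+(a_dD^kU^{\Delta}/P)^{1/2s}\big).
\]

To pass from $\Sigma$ to $\widehat\nu/X$, separate the variables in the smooth function of $uv$ by Mellin inversion. In case (c), split $u$ and $v$ into classes modulo $ll'B_1$, at a total cost $D^{O(1)}=M^{O(\rho)}$. Within a fixed pair of classes the term $D^{-1}$ is too large to afford this cost, so in case (c) we run the argument above with $D$ replaced by $D'=U^{1/(10k)}$. Then $\Sigma\ll M^{-c'/(tk\log k)}$ with $c'>0$ absolute. As $\rho\,tk\log k\to0$, we obtain \eqref{min}.

In case (b), $\omega_p$ does not depend on $v$, and $\sum_{l'}\prod_{p\mid l'}|\omega_p-1|\leq M^{o(1)}$ for each $u$. So we only need to split modulo $lB_1$, at a cost $Y^{O(1)}$. Take $s=\frac k2(\log k+O_\varepsilon(1))$ with $\Delta\leq\varepsilon/16$. By \eqref{long}, $\Sigma\ll M^{o(1)}(D^{-1}+M_\cC^{-(1-3\varepsilon/8)/4s})$, and \eqref{min} follows again.
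\end{proof}

Next comes a variant of the arithmetic level inequality of Green and Sawhney \cite{GS}. Like theirs, it rests on global hypercontractivity \cite{KLLM}.

\begin{lemma}\label{level}
Let $f$ be a complex function on a cell $c$ with $M_c\geq M^{3/4}$. Suppose that $|f|\leq M^\rho$, and put $S=S(f;c)$. For $Q\leq Z\leq D$ we have, in the standard coordinate,
\[
\|F^{(Z)}\|_{2r}\ll SZ^\delta,\qquad\sum_{\xi\in\Xi(Z)}|\langle f(x)e(\xi x)\rangle_c|^2\ll S^2Z^{2\delta}.
\]
\end{lemma}
\begin{proof}
All $q$ and $b$ below are rough and squarefree. Let $\mathfrak m(q)=q$ for the first assertion and $\mathfrak m(q)=\lambda(q)^2$ for the second. We show that $\|F\|_{2r}\ll SZ^\delta$, where $F$ is the function on $\prod_p\Z/\mathfrak m(p)\Z$ which has the Fourier coefficients of $f$ at the frequencies with $q(\xi)\leq Z$, and no others. Choose an even $s$ between $\log M/(16\log Z)$ and $\log M/(8\log Z)$, and put $\delta_1=\delta/10$. Then $4r\leq s\ll1$ and $\|f\|_\infty^{1/s}\leq Z^{\delta_1/2}$.

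For a function $H$ on the product, let $D_{b,z}H$ be obtained by applying $1-\E_p$ for each $p\mid b$ and then fixing those coordinates to be $z$. Let $\mathsf T=\prod_p(\E_p+\zeta(1-\E_p))$. If $\zeta$ is small in terms of $s$, then
\[
\|\mathsf TH\|_s^s\leq\sum_b\E_z\|D_{b,z}H\|_2^s .
\]
Indeed, this holds for functions with values in a Hilbert space, by induction on the number of coordinates. The step is the inequality $\E|a+\zeta\Delta|^s\leq(|a|^2+\E|\Delta|^2)^{s/2}+\E|\Delta|^s$ for $\E\Delta=0$, which follows from Taylor's theorem. Suppose that all frequencies of $H$ have $q(\xi)\leq Z$. Then $\sum_b\E_z\|D_{b,z}H\|_2^2\leq M^{o(1)}\|H\|_2^2$ by the divisor bound, and applying the inequality to $\mathsf T^{-1}H$ gives
\begin{equation}\label{hyp}
\|H\|_s\leq M^{o(1)}\max_{b,z}\|D_{b,z}H\|_2 .
\end{equation}

Let $E_q(x)$ be $\mathfrak m(q)/X_c$ times the sum of $|f|$ over the class of $x$ modulo $\mathfrak m(q)$. Assume first that $E_q\leq L$ for all $q\leq Z$, where $L\geq1$. Form $F^{b,z}$ from $\mathfrak m(b)\one_{x\equiv z\,(\mathfrak m(b))}f$ as $F$ was formed from $f$, using the frequencies with $q(\xi)\leq Z/b$ coprime to $b$. Let $J=\max_{b,z}\|F^{b,z}\|_2$. Each $D_{b',z'}F^{b,z}$ is a signed sum, over $b''\mid b'$, of orthogonal projections of functions $F^{bb'',z''}$. So \eqref{hyp} gives $\|F^{b,z}\|_s\leq M^{o(1)}J$.

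The frequencies of $|F^{b,z}|^s$ have denominators at most $Z^{2ks}\leq X_c/\mathfrak m(b)$. Majorizing by a Fej\'er kernel, we see that its mean over the integers of the cell in the class $z$ is $\ll\|F^{b,z}\|_s^s$. By H\"older's inequality,
\begin{equation}\label{dual}
\|F^{b,z}\|_2^2=\frac{\mathfrak m(b)}{X_c}\sum_{x\equiv z}f(x)\overline{F^{b,z}(x)}\ll E_b(z)^{1-1/s}Z^{\delta_1}J .
\end{equation}
Hence $J\ll LZ^{\delta_1}$ and $\|F\|_s\ll LZ^{2\delta_1}$.

In general let $f^*=\max_{q\leq Z}E_q/(Sq^{\delta_1})$. Let $f_0$ be the part of $f$ where $f^*\leq1$, and $f_j$ the part where $2^{j-1}<f^*\leq2^j$. The above applies to $f_j$ with $L=2^jSZ^{\delta_1}$. Since $\E_zE_q(z)^R\leq S^Rq^8$, we have
\[
\langle|f_j|\rangle_c\ll\sum_q(2^jSq^{\delta_1})^{1-R}S^Rq^8\ll2^{-j(R-1)}S .
\]
So the function $F_j$ formed from $f_j$ has $\|F_j\|_{4r}\ll2^jSZ^\delta$, and \eqref{dual} with $b=1$ gives $\|F_j\|_2\ll2^{-jR/5}SZ^\delta$. Interpolate between these bounds and sum over $j$.
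\end{proof}

\begin{lemma}\label{pair}
For $i=1,2$, let $f_i$ be supported on $A\cap\cC_i$, with $|f_i|\leq M^{(1-7\varepsilon/8)\rho}$ and $S(f_i;\cC_i)\leq S$. Let $Z=Q^rY$. If $\chi_1,\chi_2$ have conductor at most $Q^r$, then
\[
\E_{x,y\in G}\,\tau(y-x)\,(\chi_1F_1^{(Z)})(x)\,(\chi_2F_2^{(Z)})(y)\ll Q^{-5r}S^2 .
\]
\end{lemma}
\begin{proof}
Put $f_i'=f_i\cdot\chi_i\circ\pi$. In the standard coordinate of $\cC$, let
\[
a(\xi)=\langle f'_1(x)e(\xi x)\rangle_{\cC_1}\langle f'_2(y)e(-\xi y)\rangle_{\cC_2}.
\]
Since $A$ is $h$-free, $\sum_{x,y}f_1'(x)f_2'(y)\nu(y-x)=0$. On $\cC_1\times\cC_2$, the factor in front of the sum defining $\nu_0(y-x)$ equals $\lambda(B_0)$. Lemma \ref{kernel} and Parseval's identity therefore give
\[
\sum_{\xi\in\Xi(D)}\mathfrak S(\xi)a(\xi)\ll M^{-(1-3\varepsilon/4)\rho}M^{(1-7\varepsilon/8)\rho}S\ll Q^{-5r}S .
\]
The average in the statement is the sum of $\tau(\xi)a(\xi)$ over a subset of $\Xi(D)$ containing $\Xi(Y)$. The two sums agree on $\Xi(Y)$. Passing to the coordinate of $\cC_i$ permutes each set $\Xi(Z')$, so Lemma \ref{level}, applied in dyadic ranges, bounds the other terms of either sum by $M^{o(1)}Y^{2\delta-\beta}S^2\ll Q^{-5r}S^2$.
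\end{proof}

\section{Reflection positivity}

The construction in this section is a shorter version of that in \cite{OA1,OA2}. The majority rule, the marked coordinates and the mixing property all come from there. We use hexagons and walks on a path in place of permutations and lists.

Let $\cV=(\Z/6\Z)^{101}$, a set of $r$ \emph{slots}, and let $\mathbf0,\mathbf2\in\cV$ be the constant vectors. A coordinate $j$ and an element $i\in\Z/6\Z$ determine a \emph{cut}. Its reflection is $w_j\mapsto2i+1-w_j$, and it exchanges the half $w_j\in\{i+1,i+2,i+3\}$ with the other half. A measure on $\Omega^\cV$ is \emph{reflection positive} if, for every cut, it is invariant under the reflection and $\int HH^*\geq0$ for every real function $H$ of the first half. Here $H^*$ is the reflected function.

\begin{lemma}\label{law}
For large $p$ there are probability measures $\cK_p=(1-\epsilon_p)\cG_p+\epsilon_p\mathcal B_p$, $\cG_p$ and $\mathcal B_p$ on $\F_p^\cV$, with $0\leq\epsilon_p\leq p^{-5}$. They depend only on $T_p$, are invariant under simultaneous translation, and satisfy the following.
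\begin{enumerate}[label=(\roman*)]
\item $\cK_p$ is reflection positive.
\item Under $\cG_p$, the density $\tau_p$ of $x_{\mathbf2}-x_{\mathbf0}$ satisfies \eqref{tau}.
\item Under either $\cK_p$ or $\cG_p$, a function of mean zero of one slot has correlation at most $p^{-\beta}$ with any function of the other slots.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a directed graph of bounded size with no loops and at most one arc between any two vertices. Replacing the factors by $1$ one at a time gives
\begin{equation}\label{count}
\Big|\E\prod_{w\to w'}T_p(x_{w'}-x_w)-1\Big|\leq k^{O(1)}p^{-1/2}.
\end{equation}
Split the vertices into two parts, and let $\Gamma$ be the product over the arcs between them, regarded as an operator on $L^2$. The trace of $((\Gamma-1)(\Gamma-1)^*)^2$ is an alternating sum of sixteen averages of the form \eqref{count}. Hence
\begin{equation}\label{op}
\|\Gamma-1\|\leq k^{O(1)}p^{-1/8}.
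\end{equation}

For $a\in\Z/6\Z$ let $a^+=a+2$ if $a$ is even and $a^+=a-2$ if $a$ is odd. This map commutes with the reflections, and $a^{++}\neq a$. For $J\subseteq[101]$ let $\cV_J=\{1,2,3\}^J\times(\Z/6\Z)^{J^c}$. Draw an arc $w\to w'$ if $w'_j=w_j^+$ for at least $51$ indices $j\notin J$. Any two such sets of indices meet, so \eqref{count} applies. Let $\kappa_J$ be the measure on $\F_p^{\cV_J}$ whose density is the product of $T_p$ over the arcs.

Label the edges of a path of length three by $1,2,3$. A closed walk of length six on this path defines a map $\Z/6\Z\to\{1,2,3\}$. Choosing a walk for each $j\in J$ gives a map $\phi:\cV\to\cV_J$. Let $\mu_J$ be the sum, over all these choices, of the images of $\kappa_J$ under $x\mapsto x\circ\phi$. It is invariant under all the reflections. Normalize $\sum_Jp^{-|J|/10}\mu_J$ to obtain $\cK_p$, and normalize its parts with $|J|\leq50$ and $|J|\geq51$ to obtain $\cG_p$ and $\mathcal B_p$. By \eqref{count} the total mass is $1+O(p^{-1/10})$, and $\epsilon_p\leq p^{-5}$.

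(i) Fix a cut in coordinate $j$, and let $j\notin J$. Identify each half of $\cV_J$ with $\cV_{J\cup\{j\}}$. In $\int HH^*d\mu_{J\cup\{j\}}$, fix $x$, the walks indexed by $J$, and the two positions of the $j$th walk at the cut. The sum over the two halves of that walk is then a square. Keeping only the walk that goes from one end of the path to the other and back, we get
\[
\int HH^*d\mu_{J\cup\{j\}}\geq\sum_\phi\int H(x\circ\phi)^2\,d\kappa_{J\cup\{j\}}=:I_J,
\]
where $\phi$ runs over the choices of walks for $J$.

The density of $\kappa_J$ is $\varrho(x)\varrho(x')\Gamma(x,x')$, where $\varrho$ is the product over the arcs inside a half. These include all the arcs of $\cV_{J\cup\{j\}}$, so $\varrho^2$ is at most $k^{O(1)}$ times the density of $\kappa_{J\cup\{j\}}$. By \eqref{op},
\[
\int HH^*d\mu_J\geq-k^{O(1)}p^{-1/8}I_J\geq-p^{-1/10}I_J .
\]
Pairing $J$ with $J\cup\{j\}$ proves (i).

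(ii) If $|J|\leq50$, then $\phi(\mathbf0)\to\phi(\mathbf2)$ is an arc, which gives the support condition. Under $\mu_\emptyset$ the pair $(x_{\mathbf0},x_{\mathbf2})$ has density $T_p\Gamma_0$, where $\Gamma_0$ is the conditional mean of the product over the other arcs. The first two moments of $\Gamma_0$ are of the form \eqref{count}, so $\|\Gamma_0-1\|_2\leq k^{O(1)}p^{-1/4}$. The other $J$ have total mass $\lesssim p^{-1/10}$.

(iii) Let $a(x_w)$ have mean zero, let $b(x')$ be a function of the other slots, and let both have norm $1$. A translation-invariant part of the measure, of mass $m$, contributes at most $\sqrt m$ to $\int ab$ by Cauchy--Schwarz. This disposes of the terms $J\neq\emptyset$. Write the density of $\mu_\emptyset$ as $\varrho(x')\Gamma(x_w,x')$. By \eqref{op} the part where $\E_{x_w}\Gamma<1/2$ has mass at most $k^{O(1)}p^{-1/4}$, so it is disposed of too. On the rest, $b\varrho$ has norm at most $k^{O(1)}$ for the uniform measure, and \eqref{op} bounds the contribution by $k^{O(1)}p^{-1/8}$. The total is $\lesssim p^{-1/20}$.
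\end{proof}

Let $\cK$ and $\cG$ be the product measures on $G^\cV$. We regard them also as $r$-linear forms, so that $\cK((F_w))=\int\prod_wF_w(x_w)\,d\cK$. For real $F$ put $\|F\|_*=\cK(F,\ldots,F)^{1/r}$. The lift of a function on a cell is always measured with the form belonging to that cell.

\begin{lemma}\label{norm}
\begin{enumerate}[label=(\roman*)]
\item $|\cK((F_w))|\leq\prod_w\|F_w\|_*$. Consequently $\|\cdot\|_*$ is a seminorm, $|\E F|\leq\|F\|_*\leq\|F\|_r$, and averaging over a coordinate of $G$ does not increase $\|F\|_*$.
\item If some $F_w$ involves only characters of conductor at least $Z$, then $|\cK((F_w))|$ and $|\cG((F_w))|$ are at most $Z^{-\beta}\prod_w\|F_w\|_{2r}$.
\item Let $\|\cdot\|$ be any seminorm whose $r$th power is a polynomial. If $F$ is a random vector taking finitely many values, with mean $\bar F$, then $\E\|F-\bar F\|^r\lesssim\E\|F\|^r-\|\bar F\|^r$.
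\end{enumerate}
\end{lemma}
\begin{proof}
(i) This is the chessboard estimate \cite{FILS}. A product of reflection positive measures is reflection positive. Assume that all $\|F_w\|_*\leq1$, and assign these functions to the slots, with repetition allowed, so as to maximize $|\cK|$. By Cauchy--Schwarz, copying either half of a cut onto the other gives another maximizer. In one coordinate, three such moves take $abcdef$ to $abccba$, to $abbaaa$ and to $aaaaaa$. So some constant assignment is a maximizer, and the maximum is at most $1$. The other claims follow from multilinearity, H\"older's inequality and translation invariance.

(ii) Conditional expectation of a function of $x_w$ on the other slots is a tensor product of maps which preserve constants and preserve mean zero. By Lemma \ref{law}(iii) it shrinks $\|F_w\|_2$ by a factor $Z^{-\beta}$. Now apply H\"older's inequality.

(iii) The polynomial $s\mapsto\E\|\bar F+s(F-\bar F)\|^r-\|\bar F\|^r$ is convex, nonnegative and zero at $0$. So on $[0,1]$ it is bounded by its value at $1$, and its coefficient of $s^r$ is $\lesssim$ that value.
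\end{proof}

We can now show that subsets of $A$ in linked cells have lifts which are far apart, unless they concentrate further at large primes.

\begin{prop}\label{sep}
Let $f_1,f_2$ be real functions as in Lemma \ref{pair}, with lifts $F_1,F_2$. Let $F_{i,c}$ be the lift of $f_i$ on a subcell $c$ of $\cC_i$. Then
\[
\|F_1\|_*^r\lesssim\|F_1-F_2\|_*^r+\sum_{i=1}^2\sum_{\substack{1<b\leq Q\\b\text{ rough}}}b^{-5}\,\E_{c\text{ of level }(b,0)}\|F_{i,c}\|_*^r+O(Q^{-\beta/2}S^r).
\]
\end{prop}
\begin{proof}
Write $\cK[H_1,H_2]$ for the form with $H_1,H_2$ in the slots $\mathbf0,\mathbf2$ and $F_1$ elsewhere, and similarly for $\cG$. By Lemma \ref{norm}(i),
\[
\|F_1\|_*^r\lesssim|\cK[F_1,F_2]|+\|F_1-F_2\|_*^r .
\]
Expand $\bigotimes_p(1-\epsilon_p)\cG_p=\bigotimes_p(\cK_p-\epsilon_p\mathcal B_p)$. In the term with $\mathcal B_p$ at the primes dividing $b$, fix those coordinates and apply Lemma \ref{norm}(i) to the others. This gives
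\begin{equation}\label{exp}
|\cK[F_1,F_2]|\leq|\cG[F_1,F_2]|+\sum_i\sum_{b>1}b^{-5}\,\E_z\big\|F_i|_z\big\|_*^r,
\end{equation}
where $b$ is rough and squarefree, and $F_i|_z$ has its coordinates at $p\mid b$ fixed to be $z$.

By Lemma \ref{level}, the terms with $b>Q$ contribute $\ll Q^{-4+r\delta}S^r$. For $b\leq Q$, let $H_z$ be the mean of $F_{i,c}$ over the subcells $c$ of level $(b,0)$ with digits $z$, averaged also over the coordinates at $p\mid b$. Then $\E_z\|H_z\|_*^r\leq\E_c\|F_{i,c}\|_*^r$. The functions $H_z$ and $F_i|_z$ have the same coefficients at conductors up to $Q/b$. So Lemma \ref{norm}(ii), Lemma \ref{level} and \eqref{Snest} give
\[
\E_z\big\|F_i|_z-H_z\big\|_*^r\ll(Q/b)^{-\beta}\,bQ^{r\delta}S^r .
\]
This accounts for the sum in \eqref{exp}.

In $\cG[F_1,F_2]$, raise the height of the two displayed lifts from $Q$ to $Z=Q^rY$, in steps from $Z'$ to at most $Z'^2$. By Lemmas \ref{norm}(ii) and \ref{level}, each step costs $O(Z'^{-\beta+2r\delta}S^r)$. Next expand the other $r-2$ lifts into characters. The coefficients have total size at most $(Q^2S)^{r-2}$. The conditional expectation of a product of these characters, given $x_{\mathbf0}$ and $x_{\mathbf2}$, is bounded by $1$ and involves primes with product at most $Q^r$. It is therefore a combination of functions $\chi_1(x_{\mathbf0})\chi_2(x_{\mathbf2})$ as in Lemma \ref{pair}, with coefficients of total size at most $Q^r$. That lemma gives $\cG[F_1^{(Z)},F_2^{(Z)}]\ll Q^{-2r}S^r$.
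\end{proof}

\section{Rank bounds at the medium primes}

Let $\cP$ be a set of medium primes and $\Pi$ their product. If $q$ is composed of primes of $\cP$, a \emph{node of level $q$} is a class modulo $\lambda(q)$ in $\prod_{p\in\cP}\Z_p$. For nodes of the same level, write $x\to_px'$ if $x'_p-x_p$ consists of nonzero $m_p$th powers. This relation passes to subnodes. It is also preserved when a node is identified with the whole space, by translating and then dividing each coordinate by the relevant power of $\lambda(p)$.

\begin{lemma}\label{rank}
There is $\kappa\geq k^{-o(1)}$ with the following property. Any set containing more than a proportion $q^{-\kappa}$ of the nodes of level $q$ contains nodes $x\neq x'$ such that, for each $p\in\cP$, either $x_p=x'_p$ or $x\to_px'$.
\end{lemma}
\begin{proof}
The group $H$ of nonzero $m_p$th powers modulo $p$ is nontrivial, so its elements sum to zero. Let $\ell_p\leq|H|$ be the least length of a nonempty sequence in $H$ with sum zero. If $|H|\geq p^\zeta$, then by \cite{BGK} the mean of any nontrivial additive character over $H$ is $O_\zeta(p^{-\zeta'})$ for some $\zeta'(\zeta)>0$, and so $\ell_p=O_\zeta(1)$. Since $p\leq k^{C_0}$, we always have $\ell_p\leq k^{o(1)}$. Let $\kappa$ be the least value of $1/(\ell_p\log p)$ over the medium primes.

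Let $s_i\in[0,p)$, for $i\in\Z/\ell_p\Z$, be the partial sums modulo $p$ of a shortest sequence. They are distinct. The maps $(i_a)\mapsto\sum_{a<v_p(q)}s_{i_a}p^{am_p}$ embed $\prod_p(\Z/\ell_p\Z)^{v_p(q)}$ in the set of nodes. Our set occupies more than a proportion $q^{-\kappa}\geq\prod_p(1-1/\ell_p)^{v_p(q)}$ of some translate of the image.

Now argue as in \cite{CFGLS,Alon}. Take the tensor product, over all the cyclic factors, of the identity minus the cyclic shift. It has rank $\prod_p(\ell_p-1)^{v_p(q)}$, so its principal submatrix on our set is not the identity. Hence two distinct points of the set differ by a vector of zeros and ones. For each $p$, look at the first digit where they differ, if there is one. Hensel's lemma, with $p\nmid m_p$, gives $x\to_px'$.
\end{proof}

We need $x\to_px'$ for every $p$. Say that a probability measure $\mu$ is \emph{$\vartheta$-spread} if $\mu(x)\leq2q^\vartheta/\lambda(q)$ for every node $x$ of every level $q$. The peeling in the next proof is in the style of the spread approximations of \cite{KZ}.

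\begin{lemma}\label{strict}
For $0<\vartheta<\kappa$ there is $J_0=J_0(h,\cP,\vartheta)$ such that every $\vartheta$-spread measure gives positive mass to two nodes $x,x'$ of level $\Pi^{J_0}$ with $x\to_px'$ for all $p\in\cP$.
\end{lemma}
\begin{proof}
We use induction on $|\cP|$, the empty case being trivial. Fix $\vartheta<\vartheta'<\kappa$ and a large $J$. While the remaining part $\mu'$ of the measure has mass at least $1/2$, choose a node $x$, of level $q$ divisible by $\Pi^J$, which maximizes $\mu'(x)\lambda(q)q^{-\vartheta'}$, and remove $\mu'|_x$. The maximum lies between $\Pi^{-J\vartheta'}/2$ and $2q^{\vartheta-\vartheta'}$. So $\log q=O(J)$, and only $O(J^{|\cP|})$ levels occur.

Each removed piece, normalized, is $\vartheta'$-spread inside its node. So is its marginal on any proper subset $\cP'$ of $\cP$. By induction, that marginal charges a pair of nodes of bounded relative level which are related at every $p\in\cP'$. Colour the piece by the list of these pairs, one for each $\cP'$. The number of colours does not depend on $J$.

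The pieces of some one level $q$ and one colour have total mass $\gg J^{-|\cP|}$. Their nodes therefore make up a proportion $\gg J^{-|\cP|}q^{-\vartheta}$ of that level, which exceeds $q^{-\kappa}$ if $J$ is large. Take $x\neq x'$ among them from Lemma \ref{rank}, and let $\cP'=\{p:x_p=x'_p\}$. Their common colour supplies subnodes of $x$ and $x'$, of positive mass, which are also related at each $p\in\cP'$. Refine these to a common level $\Pi^{J_0}$.
\end{proof}

\section{The density increment and end of the proof}\label{inc}

We now prove Theorem \ref{main}. Let $\cP$ consist of all the medium primes. Put $\vartheta=2R\theta$, which is less than $\kappa$, and take $J_0$ from Lemma \ref{strict}. Let $W$ be the largest power of $\Pi$ not exceeding $M^{\varepsilon_1}$. The \emph{leaves} of a cell are its subcells of level $(W,0)$. For rough $q$, a subcell has \emph{type} $(q,i)$ if it has level $(qB^i,i)$. Write $\alpha(c)=\langle\one_A\rangle_c$.

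\subsection{Choosing a cell}
Some cell with interval $(0,N]$ and index $d_0$ has $\alpha\geq\sigma$. Among its subcells with $M_\cC\geq W$, choose $\cC$ to maximize
\[
M_\cC^\theta\big(\E_{y\text{ leaf of }\cC}\,\alpha(y)^R\big)^{1/R}=:M_\cC^\theta\alpha_* .
\]
Then $\sigma\leq\alpha_*\ll1$ and $M_\cC\gg M^{1-\rho/\theta}$. In particular all subcells $c$ with $M_c\geq M_\cC/W^2$ are long. For every subcell $c$ with $M_c\geq W$,
\begin{equation}\label{max}
\E_{y\text{ leaf of }c}\,\alpha(y)^R\leq(M_\cC/M_c)^{R\theta}\alpha_*^R .
\end{equation}

Parametrize the class of $\cC$ at each medium prime as $a+b_pp^{m_pv_p(d)}\Z_p$. The nodes of level $q$ then become the subcells of level $(q,0)$. Since medium primes are odd and do not divide $m_p$, the relation $x\to_px'$ makes the difference of the classes admissible at $p$. Let $\mu$ be the probability measure with density $(\alpha(y)/\alpha_*)^R$ on each leaf $y$. By \eqref{max} and Jensen's inequality,
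\begin{equation}\label{mu}
\mu(x)\leq q^{R\theta}/\lambda(q)\qquad\text{for every node $x$ of level }q\mid W.
\end{equation}

For a function $f$ on a node $x$, put
\[
S^*(f;x)^R=\sum_{qB^i4^{i/k}\leq M^{1/2}}q^{-4}4^{-i}\,\E_{c\text{ of type }(q,i)}\langle|f|\rangle_{x\cap c}^R ,
\]
where $c$ runs over subcells of $\cC$. If $y$ is a leaf of $\cC$, then $y\cap c$ is a leaf of $c$. So \eqref{max} and \eqref{B} give
\[
\E_yS^*(\one_A;y)^R\leq\alpha_*^R\sum_{q,i}q^{-2}2^{-i}\leq4\alpha_*^R .
\]
Call a leaf \emph{good} if $\alpha(y)\geq\alpha_*/2$ and $S^*(\one_A;y)^R\leq16\alpha(y)^R$. The good leaves have $\mu$-mass at least $1-2^{-R}-1/4\geq1/2$.

\subsection{Choosing two nodes}
A \emph{pair} $(x,E)$ consists of a node $x$ of level dividing $W$ and a nonempty union $E\subseteq x$ of good leaves. We attach to it the function
\[
f_{x,E}=\sum_{y\subseteq E}\frac{\mu(y)}{\mu(E)}\,\frac{X_x}{X_y}\,\frac{\one_{A\cap y}}{\alpha(y)}\leq\frac{2W^k}\sigma\leq M^{(1-7\varepsilon/8)\rho}.
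\]
Its mean and its lift on $x\cap c$ are the $\mu$-averages of those of $\one_A/\alpha(y)$ on $y\cap c$. Hence it has mean $1$ on $x$, and $S^*(f_{x,E};x)^R\leq16$. It follows that
\begin{equation}\label{S}
\E_{c\text{ of type }(q,i)}S(f_{x,E};x\cap c)^r\lesssim(q^44^i)^{r/R}\leq q^{1/2}(1-\eta)^{-i/2}.
\end{equation}

The \emph{profile} $\mathbf F_E=(F_c)_c$ is the family of lifts of $f_{x,E}$ on the cells $x\cap c$, for all types with $q(4B)^i\leq W$. The seminorm on $x\cap c$ does not depend on $x$. We may therefore measure all profiles by the single seminorm
\[
\tn{\mathbf F}^r=\sum_{q(4B)^i\leq W}q^{-2}(1-\eta)^i\,\E_{c\text{ of type }(q,i)}\|F_c\|_*^r .
\]
The type $(1,0)$ shows that $\tn{\mathbf F_E}\geq1$. Since $\|F_c\|_*\leq Q^2S(f_{x,E};x\cap c)$, \eqref{S} shows that $\tn{\mathbf F_E}\lesssim Q^2$. It also shows that the types with $q(4B)^i>W^{1/2}$ contribute $o(1)$ to the sum, because $\varepsilon_2$ is much smaller than $\varepsilon_1$.

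Let $K\geq r$ be large in terms of $h$ and $J_0$. For a pair whose node has level $l$, put
\[
\varrho(x,E)=\mu(E)\lambda(l)l^{-\vartheta},\qquad\Theta(x,E)=\varrho(x,E)\tn{\mathbf F_E}^K.
\]
Call the pair \emph{stable} if $\varrho(x',E\cap x')\leq\varrho(x,E)$ for all subnodes $x'$ of level dividing $W$. Let $\Theta^*$ be the maximum of $\Theta$ over stable pairs. We claim that
\begin{equation}\label{four}
\Theta(x,E)\leq4\Theta^*\qquad\text{for every pair.}
\end{equation}
To see this, repeatedly choose a subnode $x_j$ of $x$ which maximizes $\varrho$ for what is left of $E$, and remove the part $E_j$ lying in it. Each $(x_j,E_j)$ is stable. If a proportion $s_j$ of $\mu(E)$ was left before this removal, then $\varrho(x_j,E_j)\geq s_j\varrho(x,E)$. By the triangle inequality,
\[
\tn{\mathbf F_E}\leq\sum_j(s_j-s_{j+1})\Big(\frac{\Theta^*}{s_j\varrho(x,E)}\Big)^{1/K}\leq\Big(\frac{\Theta^*}{\varrho(x,E)}\Big)^{1/K}\int_0^1s^{-1/K}ds .
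\]
Since $(1-1/K)^{-K}\leq4$, the claim follows.

Fix a stable pair $(x,E)$ attaining $\Theta^*$, with $x$ of level $l$. Applying \eqref{four} to $\cC$ and all its good leaves gives $\Theta^*\geq1/8$. By \eqref{mu}, $l^{R\theta}\ll Q^{2K}$. Hence $l\Pi^{J_0}\mid W$ if $\varepsilon_2$ is small enough.

Let $x'$ be a subnode of $x$ of level $l\Pi^{J_0}$, chosen with probability $m(x')=\mu(E\cap x')/\mu(E)$. The profile $\mathbf F_{E\cap x'}$ has mean $\mathbf F_E$, and by \eqref{four} its norm is at most $(4/m(x'))^{1/K}\tn{\mathbf F_E}$. Lemma \ref{norm}(iii) and concavity give
\[
\E\tn{\mathbf F_{E\cap x'}-\mathbf F_E}^r\lesssim\big((4\lambda(\Pi^{J_0}))^{r/K}-1\big)\tn{\mathbf F_E}^r .
\]
For large $K$ we therefore have $\tn{\mathbf F_{E\cap x'}-\mathbf F_E}\leq\eta\tn{\mathbf F_E}$ with probability at least $1/2$. By stability, the normalized restriction of $\mu|_E$ to these subnodes is $\vartheta$-spread inside $x$. Lemma \ref{strict} supplies two of them, $x'$ and $x''$, with $x'\to_px''$ for every medium $p$. Their profiles $\mathbf F'$ and $\mathbf F''$ satisfy
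\begin{equation}\label{close}
\tn{\mathbf F'-\mathbf F''}^r\lesssim\eta Z,\qquad\text{where }Z=\tn{\mathbf F'}^r+\tn{\mathbf F''}^r\geq2 .
\end{equation}

\subsection{The contradiction}
Averaging over $c$ of type $(q,i)$, put
\[
n(q,i)=\E_c\big(\|F'_c\|_*^r+\|F''_c\|_*^r\big),\qquad\Delta(q,i)=\E_c\|F'_c-F''_c\|_*^r .
\]
Let $q(4B)^i\leq W^{1/2}$, and let $c$ have type $(q,i)$ and index $d'$. Take a subcell $c_1$ of $c$ of type $(1,1)$ in the first quarter of its interval. Obtain $c_2$ from $c_1$ by moving to the third quarter and adding $b_pp^{m_pv_p(d')}$ to the class at each exceptional prime. The difference of the classes there is $b_pp^{m_pv_p(d')}(1+p^{2m_p}\Z_p)$, which is admissible because $2m_p-v_p(m_p)\geq2$. Thus $x'\cap c_1$ and $x''\cap c_2$ are linked in $x\cap c$, with $B_0=B\Pi^{J_0}$, and Proposition \ref{sep} applies to $F'_{c_1}$ and $F''_{c_2}$.

Each of $c_1$ and $c_2$ runs over a quarter of the subcells of $c$ of type $(1,1)$. The lifts on all these subcells average to the lift on $c$, and they are measured by the same seminorm. By Lemma \ref{norm}(iii),
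\[
\E\|F'_{c_1}-F'_c\|_*^r+\E\|F''_{c_2}-F''_c\|_*^r\lesssim n(q,i+1)-n(q,i).
\]
Proposition \ref{sep}, the triangle inequality and \eqref{S} now give
\begin{align*}
n(q,i)\lesssim{}&n(q,i+1)-n(q,i)+\Delta(q,i)+\sum_{\substack{1<b\leq Q\\b\text{ rough}}}b^{-5}n(qb,i+1)\\
&+O\big(Q^{-\beta/2}q^{1/2}(1-\eta)^{-i/2}\big).
\end{align*}
Multiply by $q^{-2}(1-\eta)^i$ and sum over $q(4B)^i\leq W^{1/2}$. The left side becomes $Z-o(1)$. On the right, the differences contribute at most $2\eta Z+o(1)$, and the terms $\Delta$ contribute $\lesssim\eta Z$ by \eqref{close}. The sum over $b$ contributes at most $2Z\sum_{b>p_0}b^{-3}$, and the error contributes $o(1)$. Hence
\[
Z\lesssim(\eta+p_0^{-1})Z+o(1),
\]
with a constant depending only on $r$. As $Z\geq2$, this is impossible when $\eta$ is small and $p_0$ is large. Theorem \ref{main} follows.\qed

\section{Large sets with no polynomial differences}

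The construction restricts digits, as in Ruzsa \cite{Ruz}. It also lets several primes share the cost of a single height function, an idea due to Krachun \cite{Kra}. What we add is a polynomial for which very many primes can take part.

\begin{proof}[Proof of Theorem \ref{lower}]
Let $p_1,\ldots,p_s$ be the first $s$ primes, with $s$ maximal subject to $\sum_i(p_i-1)\leq k$. Then $s\geq2$ and $s\gtrsim\sqrt{k/\log k}$. Put $L=p_1\cdots p_s$ and
\[
g_i(x)=\frac L{p_i}x+1,\qquad h(x)=(Lx+1)^{k-\sum_i(p_i-1)}\prod_{i=1}^sg_i(x)^{p_i-1}.
\]
Every $\Z_p$ contains a root of some $g_i$, so $h$ is intersective. All the linear factors other than $g_i$ are $1$ modulo $p_i$. By Fermat's little theorem, for $n\geq1$,
\begin{equation}\label{digit}
h(n)\in p_i^{j(p_i-1)}(1+p_i\Z),\qquad\text{where }j=v_{p_i}(g_i(n)).
\end{equation}

For a positive integer $H$ let $J_i=\lfloor\log H/\log p_i\rfloor$, and let $n(H)$ be the least positive $n$ with $p_i^{J_i}\mid g_i(n)$ for all $i$. The function $n(H)$ is nondecreasing and unbounded, and $n(H+1)\equiv n(H)$ modulo $\prod_ip_i^{J_i}\geq H^s/L$. So $n(H)\gg H^s$ for infinitely many $H$. For such an $H$ take $N=n(H)^k$.

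For $0\leq j<J_i$, let $x_{i,j}$ be the base $p_i$ digit of $x$ in position $j(p_i-1)$. These digits are periodic in $x$ with period at most $H^k\leq N$. So the set $A'$ of $x\in[N]$ with every $x_{i,j}\leq p_i-2$ has density
\[
\gg\prod_i(1-1/p_i)^{J_i}\geq H^{-\sum_p2/(p\log p)}\geq H^{-4}.
\]
Define $H_i(x)=\sum_jx_{i,j}p_i^{J_i-1-j}<H$. Let $A$ be the largest subset of $A'$ on which $\sum_iH_i$ is constant. Then $|A|\gg NH^{-5}\gg N^{1-5/(sk)}$.

Suppose that $x,y\in A$ and $y-x=h(n)$ with $n\geq1$. If $v_{p_i}(g_i(n))\geq J_i$, then $H_i(y)=H_i(x)$. Otherwise \eqref{digit} shows that $y_{i,j}=x_{i,j}+1$ at the first $j$ where the digits differ, so $H_i(y)>H_i(x)$. As $\sum_iH_i$ is constant on $A$, the first alternative holds for every $i$. Thus $n\geq n(H)$ and $h(n)>N$, which is absurd. So $A$ is $h$-free.
\end{proof}

\end{document}
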